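\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bc}{\mathbf c}
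\newcommand{\oZ}{\overline Z}

\title[Convex plus concave elliptic equations]
{Classical and singular solutions of convex plus concave elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study viscosity solutions of $F_1(D^2u)+F_2(D^2u)=0$, where $F_1$ is convex, $F_2$ is concave, and both are uniformly elliptic. These are the Isaacs equations with separated controls. We prove that the Evans--Krylov theorem fails in this class: in high dimensions, an explicit real analytic equation of this form has a solution with unbounded Hessian. We also prove that this can happen only if the cones generated by the two control sets are disjoint. When they meet, as they do for rotation invariant equations, every solution is $C^{1,1}$ and twice differentiable at every point, and it is smooth if the operator is smooth. For a large class of nonsmooth equations, including $\Delta u+(u_{11})^+-(u_{22})^-=0$, we obtain a universal $C^{2,\alpha}$ estimate in all dimensions. The singular solution is built by a renormalization argument whose small parameter is the inverse of the dimension.
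\end{abstract}

\maketitle

\section{Introduction}

We begin with a short computation. Let $F_1$ be convex and $F_2$ concave, both smooth and uniformly elliptic, and let $u$ be a smooth solution of
\begin{equation}\label{eq:main}
 F_1(D^2u)+F_2(D^2u)=0 .
\end{equation}
Differentiating twice shows that $F_1(D^2u)$ is a subsolution of the linearized equation. Collins \cite{Col} observed this, and deduced an a priori $C^{2,\alpha}$ estimate for smooth solutions in terms of $\|D^2u\|_{L^\infty}$. Written as
\begin{equation}\label{eq:isaacs}
 \sup_{A\in\mathcal A_1}\ \inf_{B\in\mathcal A_2}
 \bigl\{\tr\bigl((A+B)D^2u\bigr)-c_1(A)+c_2(B)\bigr\}=0,
\end{equation}
equation \eqref{eq:main} is the Isaacs equation of a game in which each player controls a separate source of noise.

An estimate that presupposes a bounded Hessian does not decide whether viscosity solutions are classical. One is led to ask:

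\begin{quote}
\emph{Does the Evans--Krylov theorem hold for the sum of a convex and a concave operator?}
\end{quote}

Solutions of convex equations are classical \cite{Ev,Kr}, while solutions of general uniformly elliptic equations need not be \cite{NV1,NV2,NTV}. Between these extremes, Cabr\'e and Caffarelli \cite{CC03} proved regularity for the \emph{minimum} of a convex and a concave operator, and a priori estimates for other nonconvex equations were found in \cite{CY,SW}. For the sum, Kovats \cite{Kov} obtained $W^{2,p}$ estimates for $C^2$ solutions of certain equations \eqref{eq:isaacs} with diagonal controls. For viscosity solutions, recent work has concerned partial regularity. The theorem of \cite{ASS} requires a $C^1$ operator and is false for general Lipschitz operators \cite{Chu}. Guti\'errez and Huang \cite{GH} extended it to sums in which one term is $C^1$. Sobral and Teixeira \cite{ST} extended it to a family of switching equations, which turn out to be of the form \eqref{eq:main}.

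Our first main result, Theorem~\ref{thm:singular}, answers the question in the negative. On $\R^{8N}\times\R^{8N}$ consider
\begin{equation}\label{eq:example}
 \frac{\Delta u}{8N}
 +\frac23\Bigl(\langle U'(D_x^2u)\rangle+\langle U''(D_x^2u)\rangle\Bigr)
 -\frac23\Bigl(\langle U'(D_y^2u)\rangle+\langle U''(D_y^2u)\rangle\Bigr)=0 .
\end{equation}
Here $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$, and $U',U''$ are two explicit linear maps from matrices to $\mathbb C$. This equation has the form \eqref{eq:main}, with $F_1$ and $F_2$ real analytic and of ellipticity ratio at most $100$. For large $N$ it has a viscosity solution that is not $C^{1,\alpha}$ for some $\alpha<1$.

The second main result, Theorem~\ref{thm:regular}, locates the obstruction. Suppose that some matrix in $\mathcal A_1$ is a multiple of some matrix in $\mathcal A_2$. Then every viscosity solution of \eqref{eq:main} is $C^{1,1}_{\rm loc}$ and twice differentiable at every point. If the operator is smooth, so is the solution. The hypothesis can always be arranged for rotation invariant equations, and for these
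\begin{equation}\label{eq:c11}
 \|D^2u\|_{L^\infty(B_{1/2})}\le C(n,\lambda,\Lambda)\osc_{B_1}u .
\end{equation}

Twice differentiability at every point is the input needed by the self-improvement theorem of \cite{ST}. Combining the two, we obtain in Theorem~\ref{thm:hinge} a universal $C^{2,\alpha}$ estimate for
\begin{equation}\label{eq:hinge}
 G(D^2u)+\sum_{i=1}^m\phi_i\bigl(\tr(A_iD^2u)\bigr)=0 ,
\end{equation}
where $G$ is any concave uniformly elliptic operator, $A_i\ge0$, and the $\phi_i$ are convex and nondecreasing. This covers $\Delta u+(u_{11})^+-(u_{22})^-=0$ in every dimension. It also shows that the singular sets estimated in \cite[Section~7]{ST} are empty.

The regularity results come from one inequality, valid for every equation \eqref{eq:main}. As one zooms in, the distances from $u$ to the quadratic polynomials add up to at most a multiple of the decrease of $F_1(D^2u)$. A singularity must therefore drive $F_1(D^2u)$ to $-\infty$. In particular there are no nonquadratic solutions homogeneous of degree two, in contrast with \cite{NV1,NTV}.

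Like the examples in \cite{NV1,NV2}, ours uses quaternions, but the method is different. There the operator is fitted to an explicit function. Here the operator is explicit and the solution is not. For large $N$, symmetric solutions of \eqref{eq:example} satisfy a first order equation in twelve variables with viscosity of order $1/N$. (For evolution equations as high-dimensional limits of elliptic ones, see \cite{Dav}.) The first order equation has a family of homogeneous profiles. Viscosity makes the solution drift slowly through this family, and we show that the drift increases the amplitude. The threshold for $N$ is not explicit, and we do not know whether \eqref{eq:main} has singular solutions in low dimensions.

Section~\ref{sec:frame} fixes the setting. Sections~\ref{sec:excess} and \ref{sec:classical} contain the regularity theory. The singular solution is constructed in Sections~\ref{sec:example}--\ref{sec:renorm}, which do not depend on them.

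\section{Mathematical framework}\label{sec:frame}

Let $\cE=\cE_{n,\lambda,\Lambda}$ be the set of functions $G$ on symmetric $n\times n$ matrices such that $G(0)=0$ and
\[
 \lambda\tr M'\le G(M+M')-G(M)\le\Lambda\tr M'\qquad(M'\ge0).
\]
It is compact for locally uniform convergence. A \emph{pair} consists of a convex $F_1\in\cE$ and a concave $F_2\in\cE$. For a pair we write
\[
 F=F_1+F_2,\qquad \Phi=\max\{F_1,-F_2\}.
\]
Constants depending only on $n,\lambda,\Lambda$ are called universal. Solutions are viscosity solutions, and we use the standard theory of \cite{CC,CIL}. A function is \emph{twice differentiable} at $x_0$ if it differs from a quadratic polynomial by $o(|x-x_0|^2)$.

Following \cite{ST}, put $(\mathcal S_{A,t}G)(M)=t[G(A+M/t)-G(A)]$. This action takes pairs to pairs. If $F(D^2u)=0$ and $P$ is a quadratic polynomial with $F(D^2P)=0$, then $t\,r^{-2}(u-P)(rx)$ solves the equation for $\mathcal S_{D^2P,t}F$.

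\begin{definition}
A pair is \emph{overlapping} if $\liminf_{|M|\to\infty}\Phi(M)/|M|\ge0$.
\end{definition}

A pair is overlapping whenever there are a linear function $L$ and constants $b_1,b_2>0$ with
\begin{equation}\label{eq:overlap}
 F_1(M)\ge b_1L(M)-o(|M|),\qquad F_2(M)\le b_2L(M)+o(|M|)\qquad(|M|\to\infty).
\end{equation}
Indeed, use the first inequality when $L(M)\ge0$ and the second when $L(M)<0$. Condition \eqref{eq:overlap} holds if the control sets in \eqref{eq:isaacs} contain proportional matrices.

We need three results from the literature.

\begin{enumerate}
\item[(A)] If $F$ is smooth and uniformly elliptic, a solution of $F(D^2u)=0$ is smooth near each point where it is twice differentiable. This is Savin's theorem \cite{Sav}, followed by Schauder theory.
\item[(B)] If $F$ is smooth and uniformly elliptic, a solution in a ball with smooth boundary values is $C^{2,\alpha}$ up to the boundary in some neighborhood of the boundary \cite[Theorem~1.3]{SS}.
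\item[(C)] Let $\mathfrak F\subset\cE$ be compact, with $\mathcal S_{A,t}G\in\mathfrak F$ whenever $G\in\mathfrak F$, $G(A)=0$ and $t>0$. Suppose that all local solutions of all equations in $\mathfrak F$ are twice differentiable at every point. Then there are $\alpha,C>0$, depending only on $\mathfrak F$, such that all solutions in $B_1$ satisfy $\|D^2u\|_{C^{0,\alpha}(B_{1/2})}\le C\osc_{B_1}u$ \cite[Theorem~5.6]{ST}.
\end{enumerate}

\section{Summing the quadratic excess}\label{sec:excess}

The first assertion of the next lemma is due to Collins \cite[Lemma~2.1]{Col}. The second follows from it by Bernstein's method.

\begin{lemma}\label{lem:sub}
Let $(F_1,F_2)$ be a smooth pair, $u$ a smooth solution of \eqref{eq:main} in $B_{3/4}$, and $\cL$ the linearization of $F$ at $u$. Then $v=F_1(D^2u)$ satisfies $\cL v\ge0$, and $\sup_{B_{1/4}}v\le C\osc_{B_{3/4}}u$ with $C$ universal.
\end{lemma}

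\begin{proof}
Let $A=DF_1(D^2u)$ and $B=DF_2(D^2u)$. Differentiate $v=F_1(D^2u)$ and $v=-F_2(D^2u)$ twice. Since $F_1$ and $-F_2$ are convex and $A,B>0$,
\[
 B^{kl}v_{kl}\ge A^{ij}B^{kl}u_{ijkl},\qquad
 A^{ij}v_{ij}\ge-A^{ij}B^{kl}u_{ijkl}.
\]
Adding gives $\cL v\ge0$.

Let $\eta\in C_c^\infty(B_{1/2})$ equal $1$ on $B_{1/4}$. On $\{v>0\}$, the Cauchy--Schwarz inequality gives $\cL(\eta^2v^2)\ge-Cv^2$. Since $\cL u_i=0$, we also have $\cL|Du|^2\ge4\lambda|D^2u|^2\ge cv^2$. Hence $\eta^2v^2+C'|Du|^2$ is a subsolution on $\{v>0\}\cap B_{1/2}$ for a universal $C'$. The maximum principle and the interior gradient estimate give the bound.
\end{proof}

Let $\vartheta\in(0,1/4)$ be the universal constant chosen in the next lemma, and let $r_j=\vartheta^j$. Fix a standard radial mollifier $\varrho_r$ supported in $B_r$. For $j\ge1$ define
\[
 \sigma_j=r_j^{-2}\min_P\|u-P\|_{L^\infty(B_{r_j})},\qquad
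 M_j=D^2(u*\varrho_{r_j})(0),
\]
where the minimum runs over quadratic polynomials with $F(D^2P)=0$. If $P_j$ attains it, then $M_j$ and $M_{j+1}$ are both within $C\sigma_j$ of $D^2P_j$. Thus
\begin{equation}\label{eq:Mj}
 |M_{j+1}-M_j|\le C\sigma_j .
\end{equation}
Moreover $|P_{j+1}-P_j|\le C\sigma_jr_j^2$ on $B_{r_j}$. If $\sum\sigma_j<\infty$, the $P_j$ therefore converge to a polynomial $P$ with $|u-P|\le Cr_j^2\sum_{i\ge j}\sigma_i$ on $B_{r_j}$. Hence
\begin{equation}\label{eq:dini}
 \textstyle\sum_j\sigma_j<\infty\quad\Longrightarrow\quad u\text{ is twice differentiable at }0 .
\end{equation}

As in \cite{CY,Col}, we apply the weak Harnack inequality near the top level of $v$. The point of the next lemma is that the outcome is linear and needs no bound on $D^2u$.

\begin{lemma}\label{lem:decay}
In the setting of Lemma~\ref{lem:sub}, let $m_j=\sup_{B_{r_j}}v$. There are universal $\vartheta$ and $C$ such that
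\[
 \sigma_{j+1}\le\tfrac12\sigma_j+C(m_j-m_{j+1})\qquad(j\ge1).
\]
\end{lemma}

\begin{proof}
We claim that the following holds for universal $\vartheta$ and $\eta_0>0$. If $u$ is a smooth solution in $B_1$ for a smooth pair, $|u|\le1$, and $\sup_{B_1}v-\sup_{B_{1/4}}v\le\eta_0$, then $\sigma_1\le1/2$.

Consider a sequence of such solutions $u_k$, with pairs $(F_1^k,F_2^k)$, along which the difference of suprema tends to zero. Put $s_k=\sup_{B_1}v_k$. By Lemma~\ref{lem:sub}, $s_k\le C$. Touching $u_k$ from below by a paraboloid gives $s_k\ge-C$. Along a subsequence, $s_k\to s$, $F_i^k\to F_i$ and $u_k\to u$ locally uniformly. By stability, $F(D^2u)=0$ and $F_1(D^2u)\le s$. By the weak Harnack inequality, $s_k-v_k\to0$ in measure on $B_{1/2}$.

We show that $F_1(D^2u)\ge s$ in $B_{1/2}$. Otherwise there is a quadratic polynomial $\varphi$, with $F_1(D^2\varphi)<s$, such that $u-\varphi$ has a strict local maximum in $B_{1/2}$. Let $E_k=\{D^2u_k\le D^2\varphi\}\cap B_{1/2}$. For large $k$ the image of $E_k$ under $D(u_k-\varphi)$ contains a fixed ball. On $E_k$, ellipticity gives
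\[
 2\lambda\tr(D^2\varphi-D^2u_k)\le F^k(D^2\varphi),
\]
so the Jacobian of this map is bounded. The area formula yields $|E_k|\ge c>0$. But $v_k\le F_1^k(D^2\varphi)$ on $E_k$, which contradicts the convergence in measure.

Thus $F_1(D^2u)=s$ in $B_{1/2}$. By the Evans--Krylov theorem there is a universal $\vartheta$ such that the quadratic Taylor polynomial $P$ of $u$ at $0$ satisfies $|u-P|\le\vartheta^2/4$ in $B_\vartheta$. Also $F(D^2P)=0$. Adding $o(1)|x|^2$ to $P$ produces a polynomial solution for $F^k$. So $\sigma_1\le1/2$ for $u_k$ when $k$ is large, and the claim follows.

To prove the lemma we may assume $\sigma_j>0$. If $m_j-m_{j+1}\le\eta_0\sigma_j$, apply the claim to $(u-P_j)(r_jx)/(\sigma_jr_j^2)$ to get $\sigma_{j+1}\le\sigma_j/2$. Otherwise $\sigma_{j+1}\le\vartheta^{-2}\sigma_j\le\vartheta^{-2}\eta_0^{-1}(m_j-m_{j+1})$.
\end{proof}

\begin{proposition}\label{prop:sum}
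There are universal $c_0,C>0$ such that, for every pair and every viscosity solution of \eqref{eq:main} in $B_1$,
\begin{equation}\label{eq:sum}
 c_0\sum_{j=1}^J\sigma_j+2c_0|M_J|+\Phi(M_J)\le C\osc_{B_{3/4}}u\qquad(J\ge1).
\end{equation}
\end{proposition}

\begin{proof}
Assume first that the pair is smooth and that $u$ is smooth in $B_{3/4}$. Summing Lemma~\ref{lem:decay} and using \eqref{eq:Mj}, we obtain
\[
 \sum_{j=1}^J\sigma_j+2|M_J|\le C\bigl(\sigma_1+|M_1|+m_1-m_J\bigr).
\]
By Lemma~\ref{lem:sub}, $\sigma_1+|M_1|+m_1\le C\osc_{B_{3/4}}u$. Since $\Phi$ is convex and $\Phi(D^2u)=v$, Jensen's inequality gives $\Phi(M_J)\le m_J$. This proves \eqref{eq:sum}. The inequality survives uniform convergence of solutions together with convergence of pairs, so it remains to approximate.

Consider a smooth pair satisfying, for some constant $K$,
\begin{equation}\label{eq:approx}
 F_1\ge\lambda\tr-K,\qquad F_2\le\lambda\tr+K .
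\end{equation}
We claim that its Dirichlet problem in a ball, with smooth data, has a solution that is smooth up to the boundary. The pairs $F_i^s=sF_i+(1-s)\lambda\tr$, $0\le s\le1$, also satisfy \eqref{eq:approx}, so $\Phi^s\ge-K$. Let $u^s$ be the corresponding viscosity solutions. They depend continuously on $s$ in the uniform norm.

The set of $s$ for which $u^s$ is smooth up to the boundary contains $0$. It is open by the implicit function theorem and Schauder theory. If $s$ lies in its closure, then \eqref{eq:sum} holds for $u^s$, after rescaling, around every interior point. Since $\Phi^s\ge-K$, \eqref{eq:dini} and (A) show that $u^s$ is smooth in the interior. By (B) and Schauder theory it is smooth up to the boundary. This proves the claim.

For a general pair, mollify $\max\{F_1,\lambda\tr-k\}$ and $\min\{F_2,\lambda\tr+k\}$ at scale $1/k$ and subtract their values at $0$. This gives smooth pairs that satisfy \eqref{eq:approx} and converge to $(F_1,F_2)$. Solve their Dirichlet problems in $B_{3/4}$ with smooth data converging uniformly to $u$. By stability and uniqueness, the solutions converge uniformly to $u$.
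\end{proof}

\section{Classical solutions}\label{sec:classical}

\begin{theorem}[Regularity for overlapping pairs]\label{thm:regular}
Let $(F_1,F_2)$ be an overlapping pair and $u$ a viscosity solution of \eqref{eq:main} in $B_1$. Then $u\in C^{1,1}_{\rm loc}(B_1)$, $u$ is twice differentiable at every point, and
\[
 \|D^2u\|_{L^\infty(B_{1/2})}\le C\Bigl(\osc_{B_1}u+K\Bigr),\qquad
 K=\sup_M\bigl(-\Phi(M)-c_0|M|\bigr)<\infty,
\]
with $C$ universal. If $F$ is smooth, then $u\in C^\infty(B_1)$.
\end{theorem}

\begin{proof}
The overlap condition makes $K$ finite. Proposition~\ref{prop:sum} then gives
\[
 \sum_{j\ge1}\sigma_j+\sup_J|M_J|\le C\Bigl(\osc_{B_{3/4}}u+K\Bigr).
\]
Apply this to $r^{-2}u(x_0+r\,\cdot)$, which solves the same equation when $B_r(x_0)\subset B_1$. The bound on the sum gives twice differentiability at $x_0$, by \eqref{eq:dini}. The bound on $M_J$ controls the Hessians of a sequence of mollifications of $u$, which gives the $C^{1,1}$ estimate. The last assertion follows from (A).
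\end{proof}

\begin{remark}
For an arbitrary pair, \eqref{eq:sum} shows that either $u$ is twice differentiable at $0$ or $|M_J|\to\infty$. In particular, every $C^{1,1}$ solution of \eqref{eq:main} is twice differentiable at every point.
\end{remark}

\begin{corollary}[Rotation invariant equations]
Let $(F_1,F_2)$ be a pair such that $F(O^TMO)=F(M)$ for all orthogonal $O$. Then every solution in $B_1$ satisfies \eqref{eq:c11} and is twice differentiable at every point. If $F$ is smooth, every solution is smooth.
\end{corollary}

\begin{proof}
Averaging over the orthogonal group, we may assume that $F_1$ and $F_2$ are invariant. Averaging their supporting linear functions at $0$ gives $F_1\ge b_1\tr$ and $F_2\le b_2\tr$ with $b_1,b_2\ge\lambda$. Hence $\Phi\ge0$ and $K=0$.
\end{proof}

For example, let $f$ be smooth, concave on $(-\infty,0]$ and convex on $[0,\infty)$, with $f(0)=0$ and $0<\inf f'\le\sup f'<\infty$. Split $f=f_1+f_2$ with $f_1(0)=0$ and $f_1'(s)=f'(s^+)-f'(0)/2$. The corollary shows that all solutions of $\tr f(D^2u)=0$ are smooth, in every dimension.

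For nonsmooth operators, Theorem~\ref{thm:regular} does not assert that the Hessian is continuous. This follows from (C) when overlap persists under all blow-ups.

\begin{theorem}[A universal $C^{2,\alpha}$ estimate]\label{thm:hinge}
Let $G\in\cE$ be concave. Let $A_i\ge0$, and let $\phi_i\colon\R\to\R$ be convex and nondecreasing, with $\phi_i(0)=0$ and $\sum_i\operatorname{Lip}(\phi_i)\tr A_i\le\Lambda$. Then every viscosity solution of \eqref{eq:hinge} in $B_1$ satisfies
\[
 \|D^2u\|_{C^{0,\alpha}(B_{1/2})}\le C\osc_{B_1}u,
\]
where $\alpha>0$ and $C$ are universal. In particular, they do not depend on $m$.
\end{theorem}

\begin{proof}
Put $h_c(s)=(s-c)^+-(-c)^+$ for $c\in\R$, and $h_{-\infty}(s)=s$, $h_{+\infty}(s)=0$. This is continuous in $(c,s)\in[-\infty,\infty]\times\R$. Let $\mathfrak F\subset\cE_{n,\lambda,2\Lambda}$ consist of the operators
\[
 F(M)=G(M)+\int h_c\bigl(\tr(AM)\bigr)\,d\nu(A,c),
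\]
where $G\in\cE$ is concave and $\nu$ is a nonnegative measure of mass at most $\Lambda$ on the compact space $\{A\ge0,\ \tr A=1\}\times[-\infty,\infty]$. The family contains the operator in \eqref{eq:hinge}. It is compact, by weak compactness of measures. It is invariant under the centered action because
\[
 t\bigl[h_c(s_0+s/t)-h_c(s_0)\bigr]=h_{t(c-s_0)}(s).
\]

By (C) and Theorem~\ref{thm:regular}, it suffices to write each $F\in\mathfrak F$ as the sum of an overlapping pair. The part of the integral over $\{c=-\infty\}$ is linear. Add it to $G$ to form a concave operator $\widetilde G$, and call the rest of the integral $Q$. For $c>-\infty$ we have $h_c(s)\ge-\min\{|s|,(-c)^+\}$, so $Q(M)\ge-o(|M|)$ by dominated convergence. Choose a linear function $L\ge\widetilde G$ and put $b=\lambda/(4\Lambda)$. Then $F_1=Q+bL$ is convex, $F_2=\widetilde G-bL$ is concave, and both are uniformly elliptic. They satisfy \eqref{eq:overlap} with $b_1=b$ and $b_2=1-b$.
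\end{proof}

\begin{corollary}[Finite switching laws]
Let $\phi$ be continuous and piecewise affine with finitely many pieces, and $\phi(0)=0$. Suppose that $A+sB>0$ for each slope $s$ of $\phi$. Then, for some $\alpha>0$, every solution of
\[
 \tr(AD^2u)+\phi\bigl(\tr(BD^2u)\bigr)=0
\]
is $C^{2,\alpha}_{\rm loc}$. Thus the singular set in \cite[Corollary~7.1]{ST} is empty.
\end{corollary}

\begin{proof}
Choose $s_-<s_+$ with $A+s_\pm B>0$ and all slopes in $(s_-,s_+)$. Put $L_\pm(M)=\tr((A+s_\pm B)M)$. The operator vanishes at $M$ exactly when, for some $\tau\in\R$,
\[
 L_+(M)=s_+\tau-\phi(\tau),\qquad -L_-(M)=\phi(\tau)-s_-\tau .
\]
Its zero set is therefore $\{-L_-=\omega(L_+)\}$, where $\omega$ is an increasing piecewise affine bijection fixing $0$. Choose a convex bijection $\omega_2$ of the same kind whose corners compensate the concave corners of $\omega$, so that $\omega_1=\omega_2\circ\omega$ is convex. The uniformly elliptic operator $\omega_1(L_+)-\omega_2(-L_-)$ has the same zero set, hence the same sign and the same solutions. Theorem~\ref{thm:hinge} applies to it.
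\end{proof}

\section{An explicit singular equation}\label{sec:example}

Let $N\ge2$ and identify $\R^{8N}$ with $\mathbb H^N\times\mathbb H^N$, where $\mathbb H$ denotes the quaternions. For $c=(c_0,c_1)\in\R\times\mathbb H=\R^5$, define
\[
 \gamma(c)(x',x'')=(c_0x'+x''\bar c_1,\ x'c_1-c_0x'').
\]
These real matrices are symmetric and trace free, and $\gamma(c)^2=|c|^2I$. Consequently
\begin{equation}\label{eq:cliff}
 \gamma(v)\gamma(c)+\gamma(c)\gamma(v)=2(v\cdot c)I,\qquad
 \gamma(v)\gamma(c)\gamma(v)=2(v\cdot c)\gamma(v)-|v|^2\gamma(c).
\end{equation}
Identify $\R^5$ with $\R\times\mathbb C\times\mathbb C$. For a symmetric $8N\times8N$ matrix $M$, define $U(M)=(U^0,U',U'')\in\R^5$ by
\[
 c\cdot U(M)=\frac1{8N}\tr\bigl(\gamma(c)M\bigr)\qquad(c\in\R^5).
\]
This completes the definition of \eqref{eq:example}. Let $F$ be its operator, and let $M_x,M_y$ denote the diagonal blocks of a $16N\times16N$ matrix $M$. Set
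\[
 F_1(M)=\frac{49\tr M_x+\tr M_y}{50\cdot8N}
 +\frac23\bigl(\langle U'(M_x)\rangle+\langle U''(M_x)\rangle-2\bigr),
 \qquad F_2=F-F_1 .
\]
Then $F_1$ is convex, and $8N\,DF_1=\diag\bigl(\frac{49}{50}I+\gamma(c),\frac1{50}I\bigr)$ with $|c|\le2\sqrt2/3<0.95$. The eigenvalues of this matrix lie in $[1/50,2]$. In the same way, $F_2$ is concave with the same ellipticity constants.

\begin{theorem}[Failure of the Evans--Krylov theorem]\label{thm:singular}
For every sufficiently large $N$, equation \eqref{eq:example} has a viscosity solution $u\in C(\overline B_2)$, $B_2\subset\R^{16N}$, such that
\[
 u(p_j)+u(-p_j)-2u(0)\ge c\,|p_j|^{2-\alpha_0}
\]
for some $c,\alpha_0>0$ and a sequence of nonzero points $p_j\to0$. In particular, $u$ is not twice differentiable at $0$, and it is not $C^{1,\alpha}$ near $0$ for any $\alpha>1-\alpha_0$.
\end{theorem}

The size of the coefficient matters. If $2/3$ is replaced by a positive number below $1/\sqrt8$, the Laplacian can be shared equally between $F_1$ and $F_2$. The pair is then overlapping, and all solutions are smooth for every $N$.

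From now on
\[
 \beta=\frac23,\qquad \eps=\frac1{4N}.
\]
Let $F^0$ be obtained from $F$ by replacing $\langle\cdot\rangle$ with $|\cdot|$. It is positively one-homogeneous, and $|F-F^0|\le2$.

\subsection{Reduction to twelve variables}

Define $m(x)\in\R^5$ by $c\cdot m(x)=\frac12\gamma(c)x\cdot x$. For $(x,y)\in\R^{16N}$ put
\[
 t=\frac{|x|^2+|y|^2}4,\quad q=\frac{|x|^2-|y|^2}4,\quad
 m(x)=(w_1,\zeta_1,\xi_2),\quad m(y)=(w_2,\zeta_2,\xi_1).
\]
The crossing of the indices of $\xi$ is intended. Write $S=(t,q,m(x),m(y))\in\R^{12}$.

The quantities $|x|^2$ and $m(x)$ encode the quaternionic Gram matrix of $(x',x'')$. Hence the fibers of $S$ are the orbits of $Sp(N)\times Sp(N)$ acting on the left, and the image of $S$ is the cone
\[
 \cK=\bigl\{|(w_1,\zeta_1,\xi_2)|\le t+q,\quad |(w_2,\zeta_2,\xi_1)|\le t-q\bigr\}.
\]
This action commutes with each $\gamma(c)$, so it preserves $F$ and $F^0$. Continuous invariant functions on $\overline B_2$ have the form $Z\circ S$, with $Z$ continuous on $\cK\cap\{t\le1\}$.

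For a covector $p\in\R^{12}$, let
\[
 H(p)=p_t+\beta\bigl(|p_{\zeta_1}|-|p_{\xi_1}|\bigr)-\beta\bigl(|p_{\zeta_2}|-|p_{\xi_2}|\bigr).
\]
Let $\mathcal G$ be the closed convex hull of the gradients of $H$. Its elements have the form $\bc=(1,0,c,c')$ with $|c|,|c'|\le\sqrt2\beta<1$.

\begin{lemma}\label{lem:reduce}
There is a vector $\cB$ of second order operators on $\R^{12}$, independent of $N$ and with coefficients linear in $S$, such that for smooth $Z$
\[
 F^0\bigl(D^2(Z\circ S)\bigr)=\cF[Z]\circ S,\qquad \cF[Z]\coloneqq H(DZ+\eps\cB Z).
\]
The operators $\bc\cdot\cB$, $\bc\in\mathcal G$, are uniformly elliptic on compact subsets of the interior of $\cK$. If $Z$ does not depend on $(t,q)$, then, with $m=m(x)$ and $m'=m(y)$,
\begin{equation}\label{eq:B}
\begin{aligned}
 \bc\cdot\cB Z={}&(t+q-c\cdot m)\Delta_mZ+2D_m^2Z(c,m)\\
 &+(t-q-c'\cdot m')\Delta_{m'}Z+2D^2_{m'}Z(c',m').
\end{aligned}
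\end{equation}
\end{lemma}

\begin{proof}
For any $\bc=(1,0,c,c')$ let $A=\diag(I+\gamma(c),I+\gamma(c'))$. The chain rule gives
\[
 \frac1{8N}\tr\bigl(AD^2(Z\circ S)\bigr)
 =\bc\cdot DZ+\frac\eps2\sum_{i,j}Z_{ij}\,A\nabla S_i\cdot\nabla S_j .
\]
By \eqref{eq:cliff}, the last coefficients are linear in $S$, affine in $(c,c')$ and independent of $N$. We define $\cB$, with zero $q$-component, by writing the last term as $\eps\,\bc\cdot\cB Z$. Comparing coefficients in $(c,c')$ gives the formula for $F^0$.

Over the interior of $\cK$ we have $|m(x)|<|x|^2/2$. By \eqref{eq:cliff}, this makes $x$ and the five vectors $\nabla m_i(x)$ linearly independent, and the same holds for $y$. Ellipticity follows because $A>0$ for $\bc\in\mathcal G$. Finally,
\[
 \tfrac12\bigl(I+\gamma(c)\bigr)\gamma(v)x\cdot\gamma(v)x
 =|v|^2\bigl(\tfrac12|x|^2-c\cdot m\bigr)+2(v\cdot c)(v\cdot m),
\]
which gives \eqref{eq:B}.
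\end{proof}

If a test function touches $Z$ relative to $\cK$, its composition with $S$ touches $Z\circ S$. So viscosity inequalities pass to $\cF$ at all points of $\cK$ with $t<1$, including those on $\partial\cK$.

\subsection{Symmetries}

Let $k$ be a large integer, to be fixed in the next section. We call $Z$ \emph{symmetric} if, for $j=1,2$ and $s\in\R$, it is invariant under
\begin{equation}\label{eq:sym}
 (\zeta_j,\xi_j)\mapsto(e^{iks}\zeta_j,e^{is}\xi_j),\qquad
 (\zeta_j,\xi_j,w_1,w_2)\mapsto(\bar\zeta_j,\bar\xi_j,-w_1,-w_2),
\end{equation}
and it is odd under the map $R$ that exchanges the indices $1,2$ and changes the sign of $q$.

The maps \eqref{eq:sym} lie in $SO(5)\times SO(5)$. By \eqref{eq:cliff}, every rotation of $m(x)$ is induced by a product of orthogonal matrices $\gamma(v)$, $|v|=1$, and conjugation by this product rotates $U$ in the same way. Thus the maps \eqref{eq:sym} come from orthogonal maps of $\R^{16N}$ that preserve $F$. The map $R$ comes from exchanging $x$ and $y$, and $-u(y,x)$ solves \eqref{eq:example} whenever $u(x,y)$ does. By uniqueness, symmetric Dirichlet data on $\partial B_2$ give a symmetric solution.

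Set
\[
 r_j=|\zeta_j|,\quad\rho_j=|\xi_j|,\quad e_j=r_j-\beta t,\quad f_j=\rho_j-\beta t,\quad
 \psi_j=\arg\bigl(\zeta_j\bar\xi_j^{\,k}\bigr)\in(-\pi,\pi],
\]
and
\[
 z=(e_1,f_1,t\psi_1,e_2,f_2,t\psi_2,q,w_1,w_2)\in\R^9 .
\]
The set $\cC=\{z=0,\ t>0\}$ is a cone over a two-dimensional torus. It lies in the interior of $\cK$ because $2\beta^2<1$. Put $d=\dist(S,\cC)/t$. The words ``near $\cC$'' mean that $d$ is below a constant depending only on $k$. There $d$ is comparable to $|z|/t$, the functions $(t,z,\arg\xi_1,\arg\xi_2)$ are coordinates, and symmetric functions depend only on $(t,z)$.

\section{Profiles, barriers and the slow drift}\label{sec:profile}

Let $a\in\mathcal I\coloneqq[1/2,9/10]$. Dropping the index $j$, define for $r,\rho\in[\beta t/4,2t]$
\[
 \Gamma=\Bigl(\frac k\rho-\frac1{ar}\Bigr)^{-1},\qquad
 \Omega=\Gamma_r+\Gamma_\rho=\Gamma^2\Bigl(\frac k{\rho^2}-\frac1{ar^2}\Bigr).
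\]
For large $k$ we have $k\Gamma=\rho(1+O(1/k))$ and $k\Omega=1+O(1/k)$. Near $\cC$, the \emph{profile} with parameter $a$ is
\[
 Z_a=W_a(t,\zeta_1,\xi_1)-W_a(t,\zeta_2,\xi_2),\qquad
 W_a=ae-kf+\tfrac12\Gamma\psi^2 .
\]
For any two functions $W,\widehat W$ of $(t,r,\rho,\psi)$, the value of $H$ at the gradient of $W(t,\zeta_1,\xi_1)-\widehat W(t,\zeta_2,\xi_2)$ is $h[W]-h[\widehat W]$, where
\begin{equation}\label{eq:h}
 h[W]=W_t+\beta\Bigl(W_r^2+\frac{W_\psi^2}{r^2}\Bigr)^{1/2}
 -\beta\Bigl(W_\rho^2+\frac{k^2W_\psi^2}{\rho^2}\Bigr)^{1/2}.
\end{equation}

\subsection{A global barrier}

We extend $Z_a$, up to fourth order errors, to a supersolution of the first order equation $H(DZ)=0$ on $\cK\cap\{0<t\le1\}$. Note that $r,\rho\le2t$ on $\cK$.

Let $\kappa=1/100$ and $\phi(t)=\kappa(1+t)/t^3$. Let $\varpi$ be smooth, even and convex, with $\varpi(s)=s$ for $s\ge\beta/4$. With $e=r-\beta t$ and $\tilde e=t\varpi(r/t)-\beta t$, put
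\[
 g^+(r,t)=\tilde e+\phi\,\tilde e^4,\qquad g^-(r,t)=e-\phi\,e^4,
\]
\[
 P^+=\tfrac12\psi^2+(1+t)\psi^4,\qquad P^-=(1-\cos\psi)-\kappa t(1-\cos\psi)^2 .
\]
Let $\chi=\chi_0(r/t)\chi_0(\rho/t)$, where $0\le\chi_0\le1$ is smooth, vanishes on $[0,\beta/4]$ and equals $1$ on $[\beta/2,\infty)$. Define
\[
 W^\pm=a\,g^\pm(r,t)-k\,g^\mp(\rho,t)+\chi\Gamma P^\pm,
\]
\[
 \oZ_a=W^+(t,\zeta_1,\xi_1)-W^-(t,\zeta_2,\xi_2)+\phi(t)\bigl(q^4+w_1^4+w_2^4\bigr).
\]

\begin{lemma}\label{lem:barrier}
For large $k$ there is $c_1>0$ such that the following hold for all $a\in\mathcal I$.
\begin{enumerate}
\item $\oZ_a$ is continuous and invariant under \eqref{eq:sym}, and $\oZ_a+\oZ_a\circ R\ge0$. Near $\cC$ it is smooth, and $\oZ_a-Z_a$ vanishes to fourth order on $\cC$.
\item If $t=1$ and $0<\theta\le1/2$, then $\theta^{-1}\oZ_a(\theta S)\le\oZ_a(S)-c_1d^4$.
\item At each point of $\cK$ with $0<t_0\le t\le1$, $\oZ_a$ is touched from above by a smooth function $\widetilde Z$ with $H(D\widetilde Z)\le-c_1d^4$ and $|D^2\widetilde Z|\le C(k,t_0)$ at that point. Near $\cC$ one can take $\widetilde Z=\oZ_a$.
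\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the definitions, since $g^+\ge g^-$ and $P^+\ge P^-$. The rescaling in (2) only changes the factors $1+t$ and $\kappa t$ of the quartic terms from $2$ and $\kappa$ to $1+\theta$ and $\kappa\theta$. Each change lowers $\oZ_a$, and the total decrease is at least $c_1d^4$.

We turn to (3). Until $k$ is fixed, constants are independent of it. We have $4\phi|e|^3\le1/2$, $4\phi|\tilde e|^3\le1/2$ and $\phi'\le-3\kappa t^{-4}$. Also $|\tilde e|\ge\frac34|e|$, and by convexity
\[
 \tilde e_t+\beta\tilde e_r=\varpi(s)+(\beta-s)\varpi'(s)-\beta\le0,\qquad s=r/t .
\]
Hence $g^\pm_r\ge0$ and $\pm(g_t^\pm+\beta g_r^\pm)\le-c(e/t)^4$. The radial part $W_0^\pm=ag^\pm(r,t)-kg^\mp(\rho,t)$ therefore satisfies
\begin{equation}\label{eq:radial}
 \pm h[W_0^\pm]\le-c\,\omega^4,\qquad \omega\coloneqq(|e|+|f|)/t .
\end{equation}

Let $T=\chi\Gamma P^\pm$. On the support of $\chi$, the derivatives $T_t,T_r,T_\rho$ are $O(\psi^2/k)$, and $T_\psi=O(t|\psi|/k)$. The radial derivatives of $g^\pm$ there lie in $[1/2,3/2]$ and equal $1+O(\omega^3)$. Expanding the square roots in \eqref{eq:h} gives
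\begin{equation}\label{eq:expand}
 h[W^\pm]-h[W_0^\pm]
 =T_t+\beta(T_r+T_\rho)-\frac\beta2\Bigl(\frac k{\rho^2}-\frac1{ar^2}\Bigr)T_\psi^2
 +O\Bigl(\frac{\psi^2\omega^3}k+\frac{\psi^4}{k^3}\Bigr).
\end{equation}
If $\min\{r,\rho\}\le\beta t/2$, then $\omega\ge\beta/2$ and the right side is $O(1/k)$. So $\pm h[W^\pm]\le-c$ there for large $k$.

Otherwise $\chi=1$ nearby, and the main term in \eqref{eq:expand} is
\[
 E^\pm=\Gamma P^\pm_t+\beta\Omega\bigl(P^\pm-\tfrac12(P^\pm_\psi)^2\bigr).
\]
Direct computation gives
\[
 P^+-\tfrac12(P^+_\psi)^2\le-3(1+t)\psi^4,\qquad
 P^--\tfrac12(P^-_\psi)^2\ge(\tfrac12-\kappa)(1-\cos\psi)^2 .
\]
Since $\rho\le2t\le2$ and $\beta=2/3$, it follows that
\[
 kE^+\le\bigl(-2+O(1/k)\bigr)\psi^4,\qquad
 kE^-\ge\bigl(\tfrac13-3\kappa-O(1/k)\bigr)(1-\cos\psi)^2 .
\]
Thus $\pm E^\pm\le-c\psi^4/k$. The error in \eqref{eq:expand} is at most $C(k^{-1/2}\omega^4+k^{-3/2}\psi^4)$. With \eqref{eq:radial}, we get $\pm h[W^\pm]\le-c(\omega^4+\psi^4/k)$ for large $k$.

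The last term of $\oZ_a$ contributes $\phi'(q^4+w_1^4+w_2^4)$ to $H$. Therefore $H(D\oZ_a)\le-c_1d^4$ wherever $\oZ_a$ is smooth.

Smoothness fails only on $\{\psi_1=\pi\}$, $\{\xi_1=0\}$ and $\{\zeta_2=0\}$. At a point with $\psi_1=\pi$ and $\zeta_1\xi_1\neq0$, replace $\psi_1$ in $P^+$ by the continuous branch through $\pi$. At a point with $\rho_1<\beta t/4$, replace $\rho_1$ in $-kg^-(\rho_1,t)$ by $\operatorname{Re}(\bar b\,\xi_1)$, where $|b|=1$ is chosen so that the two agree at the point. Treat $r_2<\beta t/4$ in the same way. These replacements can only raise the function nearby. They preserve the computation above, and they have uniformly bounded second derivatives.
\end{proof}

\subsection{The drift of the profile}

Put
\[
 b_1=\frac{1-a^2}{\beta(a-1/k)},\qquad
 b_2=\frac{(1-2\beta^2)(1+a^2)}{\beta^2(a-1/k)^2},\qquad
 X=\beta b_1-ab_2,\qquad Y=\beta b_1-\frac{b_2}k,
\]
and
\[
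 \ell_a=X(e_1-e_2)-Y(f_1-f_2)-2b_1q .
\]
Since $(1-2\beta^2)/\beta^2=1/4$, as $k\to\infty$ we have, uniformly on $\mathcal I$,
\[
 X\to\frac{3-5a^2}{4a},\qquad Y\to\frac{1-a^2}a .
\]
We now fix $k$ so large that Lemma~\ref{lem:barrier} holds and
\begin{equation}\label{eq:signs}
 Y\ge\tfrac1{10}\ \text{ on }\mathcal I,\qquad
 X-\frac{aY}k>0\ \text{ at }a=\tfrac12,\qquad
 X-\frac{aY}k<0\ \text{ at }a=\tfrac9{10}.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $\bc=DH(DZ_a)$. There is a positive definite $10\times10$ matrix $\mathsf A$, depending only on $k$, such that the following hold near $\cC$, uniformly for $a\in\mathcal I$ and $0<t_0\le t\le1$. For every smooth $\varphi(t,z)$,
\begin{align}
 \bc\cdot D\varphi&=\varphi_t+O\bigl(d^2|D\varphi|\bigr),\label{eq:lin1}\\
 \bc\cdot\cB\varphi&=t\tr(\mathsf AD^2\varphi)+O\bigl(d|D^2\varphi|+|D\varphi|\bigr),\label{eq:lin2}
\end{align}
where the derivatives on the right are taken in $(t,z)$. Moreover,
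\begin{equation}\label{eq:drift}
 H(DZ_a)=O(d^4),\qquad \bc\cdot\cB Z_a=\ell_a/t+O(d^2).
\end{equation}
\end{lemma}

\begin{proof}
On $\cC$ the gradients of $Z_a$ in $\zeta_j$ and $\xi_j$ have lengths $a$ and $k$, so $H$ is smooth near $DZ_a$. In the variables $(t,r,\rho,\psi)$, the linearization of \eqref{eq:h} at $W_a$ is
\[
 \partial_t+\beta\partial_r+\beta\partial_\rho-\frac{\beta\Omega}{\Gamma}\,\psi\,\partial_\psi+O(\psi^2).
\]
By Euler's identity for $\Gamma$, we have $\beta\Omega/\Gamma=1/t+O(d)$. So this vector field sends $e$, $f$ and $t\psi$ to $O(d^2)$. Since $\bc$ has no $q$ or $w_j$ components, \eqref{eq:lin1} follows.

Where $\psi_1=\psi_2=0$, the components of $\bc$ along $\zeta_j$ and $\xi_j$ are $\beta\zeta_j/r_j$ and $\beta\xi_j/\rho_j$. In particular, on $\cC$ they do not depend on $a$. Then \eqref{eq:lin2} follows from Lemma~\ref{lem:reduce}, homogeneity, and invariance under the rotations in \eqref{eq:sym}.

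The expansion \eqref{eq:expand}, with radial part $ae-kf$ and $T=\Gamma\psi^2/2$, has vanishing main term and error $O(\psi^4)$. This proves the first formula in \eqref{eq:drift}.

The smooth function $\bc\cdot\cB Z_a$ is invariant under \eqref{eq:sym}, so its expansion at $\cC$ has no terms linear in $\psi_j$ or $w_j$. It is enough to compute it at $\psi_1=\psi_2=0$. With $G=ar-\rho/k$ we have $\Gamma=ar\rho/(kG)$. At $\psi=0$, the second radial derivatives of $W_a$ vanish, and
\[
 \Delta_\zeta W_a=\frac ar+\frac\Gamma{r^2}=\frac{a^2}G,\qquad
 \Delta_\xi W_a=-\frac k\rho+\frac{k^2\Gamma}{\rho^2}=\frac1G .
\]
As a function of $S$, $Z_a$ does not depend on $(t,q)$. Hence \eqref{eq:B} gives
\[
 \bc\cdot\cB Z_a=(t+q-\beta r_1-\beta\rho_2)\Bigl(\frac{a^2}{G_1}-\frac1{G_2}\Bigr)
 +(t-q-\beta r_2-\beta\rho_1)\Bigl(\frac1{G_1}-\frac{a^2}{G_2}\Bigr).
\]
On $\cC$ both first factors equal $(1-2\beta^2)t$, and $G_j=\beta(a-1/k)t$. The second factors equal $-b_1/t$ and $b_1/t$, so the sum vanishes there. Its linear part, multiplied by $t$, is
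\[
 b_1\bigl[-2q+\beta(e_1-e_2)-\beta(f_1-f_2)\bigr]
 -b_2\bigl[a(e_1-e_2)-k^{-1}(f_1-f_2)\bigr]=\ell_a .\qedhere
\]
\end{proof}

The lemma shows that
\[
 Z^\eps\coloneqq Z_a+\eps\log(1/t)\,\ell_a
 \quad\text{satisfies}\quad \cF[Z^\eps]=O(d^4+\eps^2)\ \text{ near }\cC .
\]
The linear part of $Z_a$ is $a(e_1-e_2)-k(f_1-f_2)$. As $t$ decreases, the coefficients $(a,k)$ thus move in the direction $(X,Y)$. By \eqref{eq:signs}, the second one grows while their ratio stays confined. We now show that true solutions follow this motion through infinitely many scales.

\section{Renormalization and growth of the amplitude}\label{sec:renorm}

Let $\delta=\eps^{7/4}$. Fix a smooth, zero-homogeneous cutoff $0\le\chi_1\le1$, invariant under \eqref{eq:sym} and $R$, supported near $\cC$ and equal to $1$ for small $d$. Put $\hat z=\chi_1z$.

\begin{definition}
A continuous symmetric function $Z$ on $\cK\cap\{t\le1\}$ is \emph{admissible with parameter} $a\in\mathcal I$ if $|F^0(D^2(Z\circ S))|\le\eps^2$ in $B_2$ in the viscosity sense, and
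\begin{equation}\label{eq:adm}
 Z\le\oZ_a+\delta\bigl(1+|\hat z|^2/\eps\bigr)\qquad\text{on }\{t=1\}.
\end{equation}
\end{definition}

Since $Z\circ R=-Z$, every upper bound for $Z$ also gives a lower bound.

\begin{proposition}\label{prop:step}
There are $\theta\in(0,1/4]$ and $c_2,\eps_0>0$ with the following property. If $\eps\le\eps_0$ and $Z$ is admissible, then
\[
 \mu^{-1}\bigl(\theta^{-1}Z(\theta S)-b\,q\bigr)
\]
is admissible, with a new parameter in $\mathcal I$, for some $b\in\R$ and some $\mu\ge1+c_2\eps$.
\end{proposition}

\begin{proof}
Let $\mathsf A'$ be the $z$-block of $\mathsf A$, and $K=2\tr\mathsf A'+1$. Suppose that $\theta\le1/4$ and that
\begin{equation}\label{eq:heat}
 V_t+t\tr(\mathsf A'D_\eta^2V)=0,\qquad |V|\le K+2+|\eta|^2
 \qquad\text{in }(\theta/2,1)\times\R^9 .
\end{equation}
This is a heat equation in the time $(1-t^2)/2$. Interior estimates give a constant $C_1\ge1$, independent of $\theta$, such that
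\begin{equation}\label{eq:taylor}
 |D_\eta V(\theta,0)|\le C_1,\qquad
 |V(\theta,\eta)-V(\theta,0)-D_\eta V(\theta,0)\cdot\eta|\le C_1|\eta|^2\quad(\eta\in\R^9).
\end{equation}
Fix $\theta=1/(4C_1)$ and $c_2=1/(20k)$. Constants may now depend on $\theta$.

Take any sequence $\eps\to0$ and admissible functions $Z$ with parameters $a$; we omit the index. It suffices to prove the conclusion along a subsequence.

\smallskip
\emph{Step 1: a global upper bound.} We claim that, for small $\eps$,
\begin{equation}\label{eq:upper}
 Z\le\oZ_a+\eps\log(1/t)\chi_1\ell_a+\delta\bigl(K+2+|\hat z|^2/\eps\bigr)
 \qquad(\theta/2\le t\le1).
\end{equation}
On $\{\theta/4\le t\le1\}$ consider
\[
 \Psi=\oZ_a+\eps\log(1/t)\chi_1\ell_a+\delta\bigl(1+K(1-t)+|\hat z|^2/\eps\bigr).
\]
When $\cF[\Psi]$ is evaluated at a point, $\oZ_a$ is replaced by the function $\widetilde Z$ of Lemma~\ref{lem:barrier}(3). Where $d$ is bounded below, that lemma gives $\cF[\Psi]\le-c+C\eps^{3/4}$.

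For small $d$, the argument of $H$ in $\cF[\Psi]$ is $D\oZ_a+p$ with $|p|\le C(\eps+\eps^{3/4}d)$. Also $DH(D\oZ_a)=\bc+O(d^3)$. By Lemma~\ref{lem:linear}, the two terms $\pm\eps\ell_a/t$ in $\bc\cdot p$ cancel, and
\[
 \bc\cdot p=-K\delta+2\delta t\tr\mathsf A'+O\bigl(\eps^2+\eps d^2+\eps^{3/4}d^3+\delta d\bigr).
\]
Taylor's formula for $H$ and Young's inequality give
\[
 \cF[\Psi]\le-c_1d^4-\delta+C\bigl(\eps^2+\eps d^2+\eps^{3/4}d^3+\delta d\bigr)\le-\delta+C\eps^2 .
\]
So $\cF[\Psi]<-\eps^2$ everywhere when $\eps$ is small.

Comparison with $C-t$ shows that $|Z|\le C$. Let $E=C_0\exp(-(t-\theta/4)/\sqrt\eps)$, with $C_0$ so large that $Z\le\Psi+E$ at $t=\theta/4$. The same inequality holds at $t=1$ by \eqref{eq:adm}. Since $H$ is Lipschitz and $\partial H/\partial p_t=1$,
\[
 \cF[\Psi+E]\le\cF[\Psi]+E'+C\eps E''\le\cF[\Psi]<-\eps^2 .
\]
Hence $Z-\Psi-E$ has no local maximum with $\theta/4<t<1$. As $E\le\delta$ for $t\ge\theta/2$, we obtain \eqref{eq:upper}.

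\smallskip
\emph{Step 2: the inner limit.} Define
\[
 V^\eps(t,\eta)=\delta^{-1}(Z-Z^\eps)(t,\sqrt\eps\,\eta),\qquad\theta/2\le t\le1 .
\]
For $\eta$ in a bounded set, $d=O(\sqrt\eps)$. There \eqref{eq:upper}, Lemma~\ref{lem:barrier}(1) and oddness give $|V^\eps|\le K+2+|\eta|^2+o(1)$, and we have $\cF[Z^\eps]=O(\eps^2)$.

Write $\nabla=(\sqrt\eps\,\partial_t,D_\eta)$. Expand $H$ at $DZ^\eps+\eps\cB Z^\eps=DZ_a+O(\eps)$. The remainder is quadratic for increments of any size, since $H$ is Lipschitz and is smooth near that point. By \eqref{eq:lin1} and \eqref{eq:lin2}, a smooth function $\varphi$ touching $V^\eps$ from above satisfies, at the contact point,
\begin{equation}\label{eq:consistency}
 \varphi_t+t\tr(\mathsf A\nabla^2\varphi)\ge
 -C\Bigl[\eps^{1/4}+\sqrt\eps\bigl(|\nabla\varphi|+|\nabla^2\varphi|\bigr)
 +\frac\delta\eps|\nabla\varphi|^2+\delta|\nabla^2\varphi|^2\Bigr].
\end{equation}
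The corresponding upper bound holds for functions touching from below.

We obtain compactness by a scaling argument in the manner of Simon \cite{Sim}. Fix a cylinder $Q=(\theta/2,1)\times B_L$. For $P=(t,\eta)$ and $P'=(t',\eta')$, put $\|P-P'\|=|t-t'|^{1/2}+|\eta-\eta'|$. Let $D_{P,P'}$ be the smaller of the distances from $P$ and $P'$ to $\partial Q$ in this metric. We claim that
\begin{equation}\label{eq:holder}
 \max_{P,P'\in\overline Q}\ D_{P,P'}^{1/2}\,
 \frac{|V^\eps(P)-V^\eps(P')|}{(\|P-P'\|+\sqrt\eps)^{1/2}}
\end{equation}
stays bounded as $\eps\to0$.

Suppose it tends to infinity along a subsequence. At a maximizing pair put $l=\|P-P'\|+\sqrt\eps$ and $\omega=|V^\eps(P)-V^\eps(P')|\le C$. Then $D_{P,P'}/l\to\infty$, $l\to0$ and $\omega\ge l^{1/2}$. With $P=(t_P,\eta_P)$, set
\[
 \widetilde V(s,y)=\frac{V^\eps(t_P+l^2s,\eta_P+ly)-V^\eps(P)}\omega,\qquad
 \tau=\frac{\sqrt\eps}l\in(0,1].
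\]
We may assume that $t_P\to t_*>0$ and $\tau\to\tau_*$. By maximality, on any bounded set and for small $\eps$,
\begin{equation}\label{eq:mod}
 |\widetilde V(P_1)-\widetilde V(P_2)|\le2\bigl(\|P_1-P_2\|+\tau\bigr)^{1/2}.
\end{equation}
If $\tau_*=0$, this gives a subsequence converging locally uniformly to a continuous function.

If $\tau_*>0$, the rescaling dilates both $t$ and $z$ by factors comparable to $1/\eps$. Every increment of $H$ has the form $H(p+p')-H(p)=\bc'\cdot p'$ with $\bc'\in\mathcal G$. By Lemma~\ref{lem:reduce}, the function $v=Z-Z^\eps$ of $(t,z)$ therefore satisfies
\[
 \eps\mathcal M^+(D^2v)+C|Dv|\ge-C\eps^2,\qquad
 \eps\mathcal M^-(D^2v)-C|Dv|\le C\eps^2,
\]
where $\mathcal M^\pm$ are Pucci operators on $\R^{10}$ with constants independent of $\eps$. For $\widetilde V$ these become uniformly elliptic inequalities with bounded drift and right side $O(\eps^3/(\delta\omega))=o(1)$. The Krylov--Safonov estimate again gives a locally uniformly convergent subsequence.

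In either case, apply \eqref{eq:consistency} to a rescaled test function and multiply by $l^2/\omega$. The error becomes $O(l^2/\omega+\sqrt\eps+\delta/\eps)$, which tends to zero. So the limit solves
\[
 \widetilde V_s+t_*\tr(\mathsf A\nabla_*^2\widetilde V)=0\quad\text{in }\R^{10},
 \qquad\nabla_*=(\tau_*\partial_s,D_y).
\]
This equation is elliptic or parabolic with constant coefficients, and its symbol vanishes only at the origin. By \eqref{eq:mod} the limit grows sublinearly. It is therefore a polynomial, hence constant. But $\widetilde V(0)=0$, while $|\widetilde V|=1$ at the image of $P'$, which stays in a bounded set. This contradiction proves that \eqref{eq:holder} is bounded.

Consequently, a subsequence of $V^\eps$ converges locally uniformly to a continuous function $V$. By \eqref{eq:consistency}, $V$ satisfies \eqref{eq:heat}. By symmetry $V(\theta,0)=0$, and
\[
 \ell'(z)\coloneqq D_\eta V(\theta,0)\cdot z
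\]
is a linear combination of $e_1-e_2$, $f_1-f_2$ and $q$. Like $\ell_a$, it is thus defined on all of $\cK$.

\smallskip
\emph{Step 3: improvement at the scale $\theta$.} Let $Z^\theta(S)=\theta^{-1}Z(\theta S)$ and
\[
 \ell^*=\eps\log(1/\theta)\,\ell_a+\eps^{5/4}\ell' .
\]
We claim that, for small $\eps$,
\begin{equation}\label{eq:improve}
 Z^\theta\le\oZ_a+\ell^*-\tfrac12c_1d^4+\tfrac12\delta\bigl(1+|\hat z|^2/\eps\bigr)
 \qquad\text{on }\{t=1\}.
\end{equation}
By \eqref{eq:upper} and Lemma~\ref{lem:barrier}(2),
\[
 Z^\theta\le\oZ_a-c_1d^4+\eps\log(1/\theta)\chi_1\ell_a
 +\delta\bigl((K+2)/\theta+\theta|\hat z|^2/\eps\bigr).
\]
Where $\chi_1\ne1$, $d$ is bounded below, and \eqref{eq:improve} follows at once. Where $\chi_1=1$, write $z=\sqrt\eps\,\eta$. Then $\eps^{5/4}|\ell'(z)|\le C_1\delta|\eta|$. Since $\theta\le1/4$, \eqref{eq:improve} follows for $|\eta|\ge L$, with $L$ a large constant independent of $\eps$. For $|\eta|\le L$, Step~2 and \eqref{eq:taylor} give
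\[
 Z^\theta=Z_a+\eps\log(1/\theta)\ell_a+\frac\delta\theta V^\eps(\theta,\theta\eta)
 \le Z_a+\ell^*+\delta\bigl(\tfrac14|\eta|^2+o(1)\bigr).
\]
In this region $d^4$ and $\oZ_a-Z_a$ are $O(\eps^2)=o(\delta)$. This proves \eqref{eq:improve}.

\smallskip
\emph{Step 4: the new parameters.} Write $\ell^*=X^*(e_1-e_2)-Y^*(f_1-f_2)+bq$, and put
\[
 \mu=1+Y^*/k,\qquad a'=(a+X^*)/\mu .
\]
Then
\[
 \mu=1+\eps\log(1/\theta)\frac Yk+O(\eps^{5/4}),\qquad
 a'=a+\eps\log(1/\theta)\Bigl(X-\frac{aY}k\Bigr)+O(\eps^{5/4}).
\]
By \eqref{eq:signs}, $\mu\ge1+c_2\eps$ and $a'\in\mathcal I$ for small $\eps$.

On $\{t=1\}$, the function $\oZ_a-a(e_1-e_2)+k(f_1-f_2)$ and its derivative in $a$ are $O(d^2)$. Hence
\[
 \oZ_a+\ell^*-bq\le\mu\oZ_{a'}+C\eps d^2\le\mu\oZ_{a'}+\tfrac12c_1d^4+C\eps^2 .
\]
With \eqref{eq:improve} and $\mu\ge1$, this shows that $\mu^{-1}(Z^\theta-bq)$ satisfies \eqref{eq:adm} with parameter $a'$. This function is symmetric. It satisfies the required viscosity inequalities because $F^0$ is positively homogeneous and is unchanged when a multiple of $D^2q$ is added to its argument.
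\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
Fix $a\in\mathcal I$. Let $u$ be the viscosity solution of \eqref{eq:example} in $B_2$ with boundary values $\eps^{-2}(\oZ_a-\oZ_a\circ R)\circ S$. These are symmetric, so $\frac12\eps^2u=Z_0\circ S$ with $Z_0$ symmetric. Since $|F-F^0|\le2$ and $-\oZ_a\circ R\le\oZ_a$, the function $Z_0$ is admissible.

Iterating Proposition~\ref{prop:step} gives admissible functions $Z_j$ and numbers $A_j,B_j$ such that
\[
 \theta^{-j}Z_0(\theta^jS)=A_jZ_j(S)+B_jq,\qquad A_j\ge(1+c_2\eps)^j .
\]
Choose a point $S_*$ near $\cC$ with $t=1$, $e_1=s$, and all other components of $z$ equal to zero, where $s>0$ is a small constant depending only on $k$. By \eqref{eq:adm} at $RS_*$ and oddness,
\[
 Z_j(S_*)\ge\tfrac12s-Cs^4-C\eps^{3/4}\ge\tfrac14s
\]
for all $j$, provided $N$ is large. Pick $p_*\in\partial B_2$ with $S(p_*)=S_*$, and let $p_j=\theta^{j/2}p_*$. Since $q=0$ at $S_*$,
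\[
 u(p_j)\ge c\,\theta^j(1+c_2\eps)^j=c'\,|p_j|^{2-\alpha_0},\qquad
 \alpha_0=\frac{2\log(1+c_2\eps)}{\log(1/\theta)}>0 .
\]
Finally, $u$ is even because $S$ is, and $u(0)=0$ because $Z_0$ is odd under $R$.
\end{proof}

\end{document}
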